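\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\boldsymbol{c}}
\newcommand{\dd}{\boldsymbol{d}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\xx}{\boldsymbol{x}}
\newcommand{\BB}{\boldsymbol{B}}
\newcommand{\DD}{\boldsymbol{\Delta}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\tl}{\widetilde{\ell}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\tf}{\widetilde{\ff}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rt}{root}

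\title{A Self-Contained Incremental Min-Cost Flow Solver\\ via Min-Ratio Cycles from Tree Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kyng, Meierhans, Probst Gutenberg and Sulser \cite{KMPS26} solve thresholded min-cost flow on incremental graphs in total time $m\cdot e^{O(\log^{20/21}m\log\log m)}$. They extract min-ratio cycles from a dynamic distance oracle, which is itself built from low-stretch trees, core graphs and expander-based spanners.

We give a proof of their theorem that needs none of these tools and uses only textbook facts as black boxes. Cycles are found from static tree covers and a four-case routing rule, and flow is sent along them through buffers instead of dynamic trees. The algorithm is deterministic, and its total time improves to $m\cdot e^{O(\log^{3/4}m)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

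Min-cost flow contains maximum flow, bipartite matching and shortest paths with negative lengths as special cases. Its incremental version, in which edges arrive one at a time, also contains incremental cycle detection. We study the following form of the problem.

\begin{definition}[Incremental thresholded min-cost flow]\label{def:mcf}
Let $G=(V,E)$ be a directed graph with incidence matrix $\BB$, capacities $\uu$, costs $\cc$ and demands $\dd\perp\one$. A flow $\ff$ \emph{routes} $\dd$ if $\BB^\top\ff=\dd$. It is \emph{feasible} if also $\boldsymbol{0}\le\ff\le\uu$. Given a threshold $F$, the task is to report, initially and after each edge insertion, whether some feasible flow has cost $\cc^\top\ff\le F$.
\end{definition}

We let $m$ bound the number of vertices and the final number of edges. As usual, \emph{polynomially bounded} means that capacities, costs and demands are integers of absolute value $m^{O(1)}$.

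\paragraph{Min-Cost Flow via Min-Ratio Cycles.}
Chen et al.\ \cite{CKL22} solved static min-cost flow in time $m^{1+o(1)}$, and their algorithm was derandomized in \cite{BCK23}. It runs an interior point method (IPM) that gives every edge a length and a gradient, and repeatedly sends flow around a cycle whose ratio of gradient to length is approximately smallest. The IPM tolerates edge insertions \cite{BLS23}, provided that such cycles can be found under arbitrary adaptive updates. The first data structure to do so in subpolynomial time per update \cite{CKL24} led to total time $m\cdot e^{O(\log^{167/168}m\log\log m)}$ for the incremental problem.

\paragraph{The Simplest Known Proofs.}
For the incremental problem, the simplest proof we know of is the one in \cite{KMPS26}. It establishes a \emph{dichotomy} for each level of the dynamic distance oracle of \cite{KMP24}: either a good cycle is visible locally, or one survives in the next, smaller graph. The dichotomy is short, but the oracle has to be imported. The oracle combines the path system of Andoni, Stein and Zhong \cite{ASZ20} with low-stretch trees, core graphs, degree control, and the expander-based spanner of \cite{CKL22} for graphs undergoing vertex splits. To route flow, the hierarchy is then embedded into a forest stored in dynamic trees.

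Other simplifications concern different settings. The dual method of \cite{BCK24} treats static and decremental graphs by maintaining min-ratio cuts with an expander hierarchy, and \cite{LW26} computes maximum flows from that data structure without the outer IPM. The combinatorial algorithm of \cite{HJS26} is static and takes time $n^{2+o(1)}$.

\subsection{Our Contribution}

We prove the main theorem of \cite{KMPS26} from first principles, with a smaller overhead.

\begin{theorem}[Incremental Min-Cost Flow]\label{thm:main}
There is a deterministic algorithm that solves incremental thresholded min-cost flow on polynomially bounded instances in total time $m\cdot e^{O(\log^{3/4}m)}$. As soon as a feasible flow of cost at most $F$ exists, it outputs one within the same time bound.
\end{theorem}

\paragraph{The Approach.}
We work in phases of about $m/k$ updates, where $k$ is subpolynomial. Within a phase we reduce the min-ratio cycle problem to the same problem on a graph that is smaller by a factor of almost $k$. The proof has three ingredients.
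\begin{enumerate}
\item \emph{Covers that are never repaired (Section \ref{sec:covers}).} At the start of a phase we cover the graph by shortest-path trees at every distance scale. Few of these trees are large or get touched by an update. Their roots become terminals, as do the points where a tree breaks. Up to fundamental cycles of the other trees, every cycle can be rewritten using walks with few edges between terminals. This replaces the vertex sparsifier of \cite{KMP24}.
\item \emph{Routing without a distance oracle (Section \ref{sec:dynamic}).} There are few terminals but many walks between them, so we keep some walks and reroute the others through these. A walk is kept if one of its ends has few kept walks. Otherwise we move both ends to nearby centers and recurse. When a move meets a deleted edge, it simply stops there. Thus a deletion creates only two new possible ends, however many kept walks it breaks. This replaces the dynamic spanner.
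\item \emph{Buffers (Section \ref{sec:solver}).} Every auxiliary edge is the concatenation of two older edges. It holds flow in a buffer and passes it to these two edges when the buffer is full. This replaces the forest embedding and the dynamic trees.
\end{enumerate}
All our graphs have the same vertex set, so we never contract, copy or split vertices, and degrees play no role. We also include the full analysis of the IPM.

\paragraph{Ideas Taken from Earlier Work.}
The IPM, its power barrier, and the recursion that alternates vertex and edge sparsification are due to \cite{CKL22}. Shifting the barrier to allow insertions follows \cite{BLS23,CKL24}. A linear cost term with an adjustable scale is classical and is combined with this barrier in \cite{SMKP26}. The final rounding is Cohen's \cite{Coh95}.

Theorem \ref{thm:dichotomy} is modeled on the dichotomy of \cite{KMPS26}, which cuts a cycle where it leaves local balls, as \cite{ASZ20} does for paths, and treats each small ball by a crude spanning tree argument. We use the covers of \cite{ABCP98} in place of the balls. Covers have been used under failures in \cite{CLPR12} and for dynamic vertex sparsifiers in \cite{HLS24}. A tree-structured hierarchy of covers in which the clusters hit by failures are singled out appears in \cite{Lon26}.

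The retirement of overloaded edges in Lemma \ref{lem:detours}, and its accounting, are from \cite{KMZ24a}, which simplifies a spanner of \cite{CKL24}. There the replacement paths come from a dynamic distance oracle, and \cite{KMZ24b} bootstraps that oracle without expanders. Lemma \ref{lem:router} removes the oracle. It combines the clustering of high-degree vertices familiar from static spanners (e.g.\ \cite{EP04}) with the batching and the projection onto damaged vertices used in the spanner of \cite{CKL22}.

\section{Preliminaries}

\paragraph{Conventions.}
We assume that $m$ is larger than a suitable constant and known in advance; otherwise we guess it by doubling and restart. Logarithms have base $2$, and $\Ot(\cdot)$ hides factors $\log^{O(1)}m$. All stored numbers have $\Ot(1)$ bits, and sets are kept in balanced search trees.

\paragraph{Graphs.}
We fix a vertex set $V$ with $|V|\le m$. A graph is a set of edges on $V$, with parallel edges allowed and loops forbidden. Isolated vertices are not stored. An \emph{update} inserts a new edge or deletes an edge. Each edge $e$ has a length $\ell(e)$ and a gradient $g(e)$, which never change. It may be traversed in both directions, and backward traversal negates its gradient. In Sections \ref{sec:covers} and \ref{sec:dynamic} all lengths lie in $[1,\ell_{\max}]$, where $\ell_{\max}=2^{O(\log^2m)}$. We write $B_G(v,r)$ for the set of vertices at distance at most $r$ from $v$.

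\paragraph{Walks, Cycles and Ratios.}
The length $\ell(P)$ and gradient $g(P)$ of a walk $P$ are sums over its edges, with multiplicity. We write $P^{-1}$ for its reversal and $P\oplus Q$ for concatenation. A \emph{cycle} is a nonempty closed walk that repeats no vertex except its start. The \emph{ratio} of a nonempty closed walk $C$ is $|g(C)|/\ell(C)$. For a set $\cC$ of closed walks, $\rho(\cC)$ is the largest ratio in $\cC$. For a graph $G$, $\rho(G)$ is the largest ratio of a cycle of $G$. An empty maximum is $0$. Since cycles can be reversed, $-\rho(G)$ is the min-ratio of \cite{CKL22}. Decomposing into cycles gives the following.

\begin{fact}\label{fact:decomp}
Every closed walk $W$ in $G$ satisfies $|g(W)|\le\rho(G)\ell(W)$. Every circulation $\DD$ in $G$ satisfies $|g^\top\DD|\le\rho(G)\sum_e\ell(e)|\DD(e)|$.
\end{fact}

\paragraph{Shortcuts.}
A \emph{shortcut} is a new edge that stands for a path of two older edges, its \emph{halves}. It has the same ends, length and gradient as that path. The halves may be shortcuts themselves. Replacing shortcuts by their halves as long as possible yields the \emph{expansion}, a walk of original edges. An original edge has \emph{height} $0$, and the height of a shortcut is one more than the larger height of its halves. An edge \emph{dies} when it is deleted, and a shortcut dies when one of its halves does. A walk is \emph{live} if none of its edges is dead.

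\section{Min-Ratio Cycles via Tree Covers}\label{sec:covers}

This section describes a single phase. It starts from a graph $G_0$ with at most $M\le m^2$ edges, which then receives $t\le M$ updates. We denote the current graph by $G$. We fix an integer $k\ge1$ and set $\beta=\lceil14\log m\rceil$.

\subsection{The Cover Hierarchy}

We need two standard static constructions, and include their proofs.

\begin{lemma}[Tree Cover, cf.\ \cite{ABCP98}]\label{lem:cover}
Given $r>0$, one can compute in time $\Ot(M)$ a family of rooted trees in $G_0$ such that every root path has length at most $\beta r/2$, every vertex lies in at most $\beta$ trees, and every vertex $v$ is assigned a tree that contains all vertices of $B_{G_0}(v,r)$.
\end{lemma}
\begin{proof}
An isolated vertex is implicitly assigned its own one-vertex tree. For the others we proceed in rounds. A round starts with $G'=G_0$ and with the set $X$ of unassigned vertices. While $X\neq\emptyset$, pick $v\in X$, write $B_j=B_{G'}(v,jr)$, and find the least even $j\ge0$ with
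\[
|X\cap B_{j+2}|\le2|X\cap B_j|\qquad\text{and}\qquad\vol(B_{j+2})\le2\vol(B_j),
\]
where $\vol$ sums degrees in $G_0$. Output a shortest-path tree of $G'$ from $v$ that spans $B_{j+1}$, and assign it to the vertices of $X\cap B_j$. Then remove $B_{j+1}$ from $G'$ and $B_{j+2}$ from $X$.

Each rejected $j$ doubles one of two quantities that are at most $m$ and $2m^2$. So $j+1\le6\log m+3\le\beta/2$. Every $x\in X$ satisfies $B_{G'}(x,r)=B_{G_0}(x,r)$ throughout the round, because this ball avoids $B_{j+1}$ when $x\notin B_{j+2}$. For $x\in B_j$ the ball lies in $B_{j+1}$, so the assignment is valid. The trees of a round are disjoint, and a round assigns at least half of the unassigned vertices. Hence there are at most $\log m+1\le\beta$ rounds. Dijkstra's algorithm explores $B_{j+2}$ in time $\Ot(\vol(B_j))$, which we charge to the removed vertices.
\end{proof}

\begin{lemma}[Short Root Paths, cf.\ \cite{ST83}]\label{lem:short}
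Given a rooted tree $T$, one can create shortcuts for subpaths of $T$, in time $\Ot(|T|)$, such that each edge of $T$ lies in at most $\log m$ of these subpaths and the path from any vertex $v$ to the root is represented by a walk $T[v]$ of $O(\log^2m)$ edges and shortcuts. Heights increase by at most $\log m$.
\end{lemma}
\begin{proof}
Partition the edges into downward paths, always continuing a path to a child with the largest subtree. Leaving such a path halves the size of the current subtree, so the path from the root to any vertex consists of $O(\log m)$ prefixes of these paths. On each path $x_0,x_1,\dots$ create a shortcut for every subpath from $x_{a2^b}$ to $x_{(a+1)2^b}$ with $b\ge1$, whose halves are the two halves of the subpath. By binary expansion, every prefix is a concatenation of $O(\log m)$ edges and shortcuts.
\end{proof}

\paragraph{Levels and Parents.}
Choose $i_{\max}=\Ot(1)$ with $\beta^{i_{\max}}/2>m\ell_{\max}$. The trees of level $0$ are the single vertices. For $1\le i\le i_{\max}$, the trees of level $i$ are given by Lemma \ref{lem:cover} with $r=\beta^i$. We apply Lemma \ref{lem:short} to every tree. For a tree $T$ of level $i$ and $v\in T$ we have
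\begin{equation}\label{eq:depth}
\ell(T[v])\le\beta^{i+1}/2.
\end{equation}
If $i<i_{\max}$, the \emph{parent} $p(T)$ is the tree of level $i+1$ assigned to $\rt(T)$. By \eqref{eq:depth}, it contains $B_{G_0}(v,\beta^{i+1}/2)$ for every $v\in T$, and in particular all vertices of $T$. We let $T_0(v)=\{v\}$ and $T_{i+1}(v)=p(T_i(v))$. Then
\begin{equation}\label{eq:ball}
B_{G_0}(v,\beta^i/2)\subseteq T_i(v)\qquad\text{for all }0\le i\le i_{\max}.
\end{equation}
The trees and the walks $T[v]$ stay fixed during the phase, even when some of their edges die.

\begin{definition}[Active Trees and Terminals]
A tree is \emph{active} if its level is at least $1$ and it has more than $k$ vertices or contains an end of an edge updated in this phase. A vertex is a \emph{terminal} if it is the root of an active tree, or an end of an edge or shortcut that died in this phase.
\end{definition}

\begin{definition}[Tree Cycles and Links]
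For each edge $e=(u,w)$ of $G_0$ and each tree $T$ containing $u$ and $w$, the closed walk $T[u]^{-1}\oplus e\oplus T[w]$ is a \emph{tree cycle}. For each edge $e=(u,w)$ present at some time in the phase, and all trees $S\ni u$ and $S'\ni w$ of levels below $i_{\max}$, the walk
\[
p(S)[\rt(S)]^{-1}\oplus S[u]^{-1}\oplus e\oplus S'[w]\oplus p(S')[\rt(S')]
\]
is a \emph{bridge}. A \emph{link} is a nonempty live subwalk of a bridge whose two ends are terminals.
\end{definition}

\begin{lemma}\label{lem:sizes}
Each edge of $G_0$ lies in $\Ot(1)$ shortcuts. Over the whole phase, $\Ot(t)$ edges and shortcuts die, there are $\Ot(M/k+t)$ terminals, and there are $\Ot(M)$ tree cycles and links, each with $\Ot(1)$ edges. All of these can be maintained explicitly in total time $\Ot(M)$.
\end{lemma}
\begin{proof}
Every vertex lies in $\Ot(1)$ trees. Hence every edge gives rise to $\Ot(1)$ tree cycles and bridges and lies in $\Ot(1)$ shortcuts, and every update activates $\Ot(1)$ trees. As $G_0$ has at most $2M$ non-isolated vertices, $\Ot(M/k)$ trees have more than $k$ vertices. A bridge has $\Ot(1)$ edges and so $\Ot(1)$ subwalks. We list each subwalk at its two ends and at its edges, and inspect it when an end becomes a terminal or an edge dies. Both events are permanent. Tree cycles are listed at their edges in the same way.
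\end{proof}

\subsection{The Dichotomy}

Either a live tree cycle has a large ratio, or every cycle can be imitated by links.

\begin{theorem}[Cover Dichotomy]\label{thm:dichotomy}
Let $q\ge0$ and suppose that every live tree cycle has ratio at most $q$. For every cycle $C$ of $G$ there are an integer $\omega\ge1$ and a closed, possibly empty, concatenation $W$ of links such that
\[
\ell(W)\le4\beta^2\cdot\omega\ell(C)\qquad\text{and}\qquad|\omega g(C)-g(W)|\le3k\beta^2q\cdot\omega\ell(C).
\]
\end{theorem}
\begin{proof}
An inactive tree $T=T_i(v)$ has the following two properties.
\begin{enumerate}
\item[(a)] Every walk in $G$ that starts at $v$ and visits a vertex outside $T$ has length at least $\beta^i/2$.
\item[(b)] Every path or cycle $R$ in $G$ from $v$ to $u$ with all vertices in $T$ satisfies
\[
\bigl|g(R)-g(T[v])+g(T[u])\bigr|\le q\bigl(\ell(R)+k\beta^{i+1}\bigr).
\]
\end{enumerate}
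For $i=0$ both are trivial, as lengths are at least $1$ and there are no loops. For $i\ge1$, the graphs $G$ and $G_0$ have the same edges at the vertices of $T$, so (a) follows from \eqref{eq:ball}. For the same reason all walks $T[x]$ are live, and each edge $e$ of $R$ forms a live tree cycle with $T$. By \eqref{eq:depth}, its length is at most $\ell(e)+\beta^{i+1}$. There are at most $k$ such edges, and the gradients of their tree cycles telescope to $g(R)-g(T[v])+g(T[u])$. This gives (b).

\emph{Case 1: for some $v\in C$, an inactive tree $T_i(v)$ contains all vertices of $C$.} Take the least such $i$ for this $v$. Then $i\ge1$, and $C$ leaves $T_{i-1}(v)$, which is also inactive. So $\beta^{i-1}\le2\ell(C)$ by (a), and (b) with $R=C$ gives $|g(C)|\le q(1+2k\beta^2)\ell(C)$. We take $\omega=1$ and let $W$ be empty.

\emph{Case 2: there is no such tree.} For $v\in C$, let $S(v)$ be the inactive tree $T_i(v)$ with the largest $i$. The cycle leaves $S(v)$ and has length at most $m\ell_{\max}$, so $i<i_{\max}$ by (a). Thus $S(v)$ has a parent, and this parent is active.

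Map each $v\in C$ to the first vertex after $v$ on $C$ that lies outside $S(v)$. This map has a periodic orbit $v_0,v_1,\dots,v_\tau=v_0$. The segments of $C$ between consecutive vertices of the orbit together go around $C$ some number $\omega\ge1$ of times. Let $S_j=S(v_j)$ and let $i_j$ be its level. The $j$-th segment consists of a path $R_j$ from $v_j$ to some $u_j$ with all vertices in $S_j$, followed by an edge $e_j=(u_j,v_{j+1})$. Its length $\lambda_j$ satisfies $\beta^{i_j}\le2\lambda_j$ by (a), and $\sum_j\lambda_j=\omega\ell(C)$.

Let $Q_j$ be the longest live prefix of $p(S_j)[\rt(S_j)]$. It stops at the root of an active tree or at an end of a dead edge, hence at a terminal. Therefore
\[
P_j=Q_j^{-1}\oplus S_j[u_j]^{-1}\oplus e_j\oplus S_{j+1}[v_{j+1}]\oplus Q_{j+1}
\]
is a link, and $W=P_0\oplus\dots\oplus P_{\tau-1}$ is closed. By \eqref{eq:depth},
\[
\ell(W)\le\sum_j\bigl(\ell(e_j)+\beta^{i_j+1}+\beta^{i_j+2}\bigr)\le(1+2\beta+2\beta^2)\sum_j\lambda_j\le4\beta^2\omega\ell(C).
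\]
The gradients of the walks $Q_j$ cancel in $g(W)$. So (b) yields
\[
|\omega g(C)-g(W)|=\Bigl|\sum_j\bigl(g(R_j)-g(S_j[v_j])+g(S_j[u_j])\bigr)\Bigr|\le q(1+2k\beta)\,\omega\ell(C).\qedhere
\]
\end{proof}

\section{Dynamic Min-Ratio Cycles via Detours}\label{sec:dynamic}

A phase has few terminals but many links. We now reroute all links through a small graph, and then recurse on that graph.

\subsection{Routing Around Blocked Edges}

This subsection ignores lengths and gradients. Let $L=\lceil\sqrt{\log m}\,\rceil$ and $D=2^L$, so that $|V|\le D^L$.

\begin{lemma}[Router]\label{lem:router}
For every $h\ge1$ there is a deterministic data structure that maintains a growing, initially empty edge set $H$ and supports the following operations in amortized time $\Ot(5^Lh)$.
\begin{itemize}
\item $\textsc{Block}(e)$ marks the edge $e$ as blocked forever.
\item $\textsc{Route}(P)$ receives a walk $P$ of at most $h$ edges, none of them blocked. It may add edges of $P$ to $H$. It returns a walk in $H$ with the same ends as $P$ and at most $5^Lh$ edges, none of them blocked.
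\end{itemize}
If $b$ edges get blocked and the received walks have at most $n$ distinct ends in total, then $|H|\le15LD^2h(n+b)$.
\end{lemma}
\begin{proof}
There are layers $j=L,\dots,1$. Layer $j$ \emph{stores} walks, at most one for each pair of distinct vertices, and a stored walk may be used in either direction. Two vertices joined by a stored walk are \emph{neighbors} in this layer. A vertex with fewer than $3D$ neighbors is \emph{light}.

At the moment a vertex $x$ gains its $3D$-th neighbor, we fix a \emph{center walk} for it as follows. If some neighbor $z$ of $x$ has been claimed by a center $c$, the center walk follows the two stored walks from $x$ to $z$ to $c$. Otherwise $x$ becomes a \emph{center}, it \emph{claims} its $3D$ neighbors, and its center walk is empty. Distinct centers claim disjoint sets.

All data of layer $j$ is erased after every $D^{j-1}$-th blocked edge, while $H$ is kept. We call the periods between erasures the \emph{epochs} of layer $j$. Each epoch of layer $j-1$ lies within an epoch of layer $j$.

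We set $\textsc{Route}=\textsc{Route}_L$. For a walk $P$ from $x$ to $y$, the procedure $\textsc{Route}_j(P)$ applies the first rule that fits in layer $j$.
\begin{enumerate}
\item If $x=y$, return the empty walk.
\item If a walk between $x$ and $y$ is stored and has no blocked edge, return it.
\item If no walk between $x$ and $y$ is stored and $x$ or $y$ is light, store $P$, add its edges to $H$, and return $P$.
\item If a walk between $x$ and $y$ is stored, let $Q_x$ and $Q_y$ be this walk, read from $x$ and from $y$. Otherwise let them be the center walks of $x$ and $y$. Cut off each of them just before its first blocked edge, if it has one. Return
\[
Q_x\oplus\textsc{Route}_{j-1}\bigl(Q_x^{-1}\oplus P\oplus Q_y\bigr)\oplus Q_y^{-1}.
\]
\end{enumerate}
No argument of a call contains a blocked edge. Hence every blocked edge on a stored walk was blocked during the current epoch of its layer.

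\emph{Termination.} We claim that the arguments of $\textsc{Route}_j$ have at most $3D^j$ distinct ends per epoch of layer $j$. This holds for $j=L$ because $|V|\le D^L$. If it holds for $j$, then an epoch of layer $j$ has at most $3D^j/(3D)=D^{j-1}$ centers. Each end passed to layer $j-1$ is such a center, or an end of one of the at most $D^{j-1}$ edges blocked in this epoch. These are at most $3D^{j-1}$ vertices, which proves the claim. In layer $1$ all vertices are therefore light. No walk stored there contains a blocked edge, since the layer is erased after every block. So rule 4 is never reached in layer $1$.

\emph{The returned walk.} Let $h_j=5^{L-j}h$. By downward induction, arguments and stored walks in layer $j$ have at most $h_j$ edges, because $Q_x$ and $Q_y$ then have at most $2h_j$ edges each. By upward induction, $\textsc{Route}_j$ returns at most $2h_1-h_j$ edges, as $4h_j+(2h_1-h_{j-1})=2h_1-h_j$. This is at most $5^Lh$. All returned edges are unblocked and lie on stored walks, hence in $H$. The time bound follows, as we can charge the choice of center walks and the erasures to the stored walks.

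\emph{The size of $H$.} Rule 3 gives a new neighbor to a light vertex. So the number of walks stored in an epoch is at most $3D$ times the number of ends seen in it. Every end in any layer is one of the $n$ given ends or an end of a blocked edge. Thus the first epoch of layer $j$ stores at most $3D(n+2b)$ walks. There are at most $b/D^{j-1}$ further epochs, and each stores at most $9D^{j+1}$ walks. Layer $j$ therefore stores at most $15D^2(n+b)$ walks overall. Each adds at most $h$ new edges to $H$, because the extensions made in rule 4 are in $H$ already.
\end{proof}

\subsection{The Dynamic Edge Sparsifier}

A walk returned by the router stays usable until one of its edges dies. Following \cite{KMZ24a}, we limit the damage of one death by blocking edges that have been used too often.

\begin{lemma}[Detours]\label{lem:detours}
Consider an online sequence of at most $n$ edge deaths and at most $nk$ \emph{requests}. A request is a nonempty walk with $\Ot(1)$ edges that is live when it arrives. Suppose that the requests have at most $n$ distinct ends. For some $\gamma=2^{O(\sqrt{\log m})}$, one can deterministically maintain in total time $\gamma nk$
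\begin{itemize}
\item a graph $H$ of live edges taken from the requests, which starts empty and undergoes at most $\gamma n$ updates, and
\item for each live request $P$, a \emph{detour} $P'$: a walk in $H$ with the same ends as $P$, at most $\gamma$ edges, and $\ell(P')\le\gamma\ell(P)$.
\end{itemize}
\end{lemma}
\begin{proof}
Group the requests into $\Ot(1)$ classes by the value of $\lfloor\log\ell(P)\rfloor$. Each class has its own router, with $h=\Ot(1)$, and $H$ consists of the live edges held by these routers. We describe one class.

To compute the detour of a live request $P$, replace each maximal unblocked subwalk of $P$ by the result of \textsc{Route} on it, and keep the blocked edges of $P$. Then add one to the \emph{load} of every unblocked edge on the detour. An edge whose load reaches $k$ is blocked, but stays in $H$; we call it \emph{retired}. When an edge dies, we block it if necessary, discard the requests that contain it, and recompute every remaining detour that contains it. Each edge keeps lists of its requests and detours for this purpose.

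A blocked edge on a live request is retired and hence in $H$. So detours lie in $H$, and they have at most $h'=5^Lh^2$ edges. Every edge of $P'$ comes from a request in the class of $P$ and thus has length at most $2\ell(P)$. This gives $\ell(P')\le2h'\ell(P)$.

Suppose that the death of $e$ forces us to recompute $P'$. Then $e$ is not on $P$, so it was supplied by \textsc{Route}, and $P'$ was counted in the load of $e$. Hence a death causes at most $k$ recomputations, and at most $2nk$ detours are computed overall. The total load is at most $2nkh'$, so at most $2nh'$ edges retire, and $b\le3nh'$ edges get blocked. The walks given to the router have at most $n+2b$ distinct ends. By Lemma \ref{lem:router}, it collects at most $15LD^2h(n+3b)=2^{O(\sqrt{\log m})}n$ edges and takes time $2^{O(\sqrt{\log m})}nk$. Each edge enters and leaves $H$ at most once.
\end{proof}

\subsection{Maintaining Candidate Cycles}

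\begin{theorem}[Dynamic Min-Ratio Cycle]\label{thm:cycles}
There is $\chi=2^{O(\log^{3/4}m)}$ for which the following holds. Let $G$ start empty and undergo at most $M\le m^2$ updates. In total time $M\chi$, one can deterministically and explicitly maintain a set $\Sigma$ of shortcuts and a set $\cC$ of closed walks in $G\cup\Sigma$, called \emph{candidates}, such that after each update:
\begin{enumerate}
\item Every candidate has at most $\chi$ edges, and $\rho(G)\le\chi\cdot\rho(\cC)$.
\item Every shortcut in $\Sigma$ has height at most $\log^2m$ and has its halves in $G\cup\Sigma$.
\item Every edge of $G$ occurs at most $\chi$ times in total in the expansions of the edges of $G\cup\Sigma$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $k=2^{\lceil\log^{3/4}m\rceil}$, and let $\Gamma$ be $\gamma$ times a sufficiently large power of $\log m$. We define a recursive structure $\cD(M)$, which treats the edges of its own input graph as indivisible.

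If $M>k/2$, we divide the updates into at most $k$ phases of at most $\lceil M/k\rceil\le2M/k$ updates. In each phase we run the construction of Section \ref{sec:covers}. After each update we pass the deaths, and then the new links as requests, to Lemma \ref{lem:detours}. By Lemma \ref{lem:sizes} we may take $n=\Ot(M/k)$. The resulting graph $H$ starts empty and undergoes at most $M'=\lfloor\Gamma M/k\rfloor$ updates, which we feed to a fresh copy of $\cD(M')$. The set $\Sigma$ consists of the live shortcuts of the phase and the shortcuts of $\cD(M')$. The candidates are
\begin{itemize}
\item the live tree cycles,
\item the closed walks $P\oplus(P')^{-1}$, where $P$ is a link and $P'$ is its detour, and
\item the candidates of $\cD(M')$.
\end{itemize}
All of this is discarded when the next phase starts.

If $M\le k/2$, we start a new phase after every update. Then no tree is active, as $G$ has at most $k$ non-isolated vertices. So there are no terminals and no links, $H$ is empty, and the recursion stops.

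Since $M'\le M/\sqrt k$, the recursion has $\Lambda=O(\log^{1/4}m)$ levels. Heights are at most $\Lambda\log m\le\log^2m$, which gives item 2. Lengths therefore grow by a factor of at most $2^{\log^2m}$, and one bound $\ell_{\max}=2^{O(\log^2m)}$ serves all levels.

\emph{Time.} By Lemmas \ref{lem:sizes} and \ref{lem:detours}, the total time satisfies $\mathrm{time}(M)\le k\,(\Gamma M+\mathrm{time}(M'))$, without the recursive term in the last level. As $kM'\le\Gamma M$, we get $\mathrm{time}(M)\le\Lambda\Gamma^\Lambda kM$.

\emph{Quality.} Let $q=\rho(\cC)$, let $C$ be a cycle of $G$, and take $\omega$ and $W$ from Theorem \ref{thm:dichotomy}. Replacing each link of $W$ by its detour gives a closed walk $W'$ in $H$ with $\ell(W')\le\gamma\ell(W)$. The candidates of the second kind give $|g(W)-g(W')|\le q(1+\gamma)\ell(W)$, and Fact \ref{fact:decomp} gives $|g(W')|\le\rho(H)\gamma\ell(W)$. Adding the error bound of Theorem \ref{thm:dichotomy} and dividing by $\omega\ell(C)$, we obtain
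\[
\rho(G)\le3k\beta^2q+4\beta^2\bigl((1+\gamma)q+\gamma\rho(H)\bigr)\le\Gamma\bigl(kq+\rho(H)\bigr).
\]
This holds at every level with the same $q$, so $\rho(G)\le\Lambda\Gamma^\Lambda kq$. Every candidate has at most $\Gamma$ edges.

\emph{Occurrences.} At any time there is one structure per level. Let $G^{(i)}$ be the input graph at level $i$, with $G^{(1)}=G$, and let $\Sigma^{(i)}$ be the live shortcuts of its phase. Each edge of $G^{(i)}$ lies in fewer than $\Gamma$ of these shortcuts, and $G^{(i+1)}\subseteq G^{(i)}\cup\Sigma^{(i)}$. By induction, an edge of $G$ occurs at most $\Gamma^i$ times in the expansions of $G^{(i)}\cup\Sigma^{(i)}$.

Thus we may take $\chi=\Lambda\Gamma^\Lambda k=2^{O(\log^{3/4}m)}$.
\end{proof}

\section{The Incremental Min-Cost Flow Solver}\label{sec:solver}

We now prove Theorem \ref{thm:main}.

\paragraph{An Initial Flow.}
Let $U_0$ bound the absolute values of the capacities, costs and demands. A feasible instance has an integral optimal flow, whose cost lies in $[-mU_0^2,mU_0^2]$. So we may assume that $F$ is an integer in $[-mU_0^2-1,mU_0^2]$. We subdivide loops. We add a vertex and join it to each $v$ by an edge of capacity $|\dd(v)|$ and cost $2mU_0^2+1$, directed so that saturating these edges routes $\dd$. No integral feasible flow of cost at most $F$ uses such an edge, so the answers do not change.

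After increasing $m$ by a constant factor, we may thus assume that a feasible integral flow is known at the start, and that $|F|$ and the absolute values of all capacities and costs are at most an integer $U=m^{O(1)}$. We will output an integral flow. An inserted edge starts with flow $0$.

\paragraph{Relaxing the Capacities.}
Let $Z=2mU^2+U+1$, $\theta=1/\lceil\log(4mZ)\rceil$ and $\delta=2^{-1/\theta}$. Then $\delta\le1/(4mZ)$, $\delta^{-\theta}=2$ and $\theta\le1/8$. Each edge has two \emph{slacks},
\[
s_e^-=\ff(e)+\delta\qquad\text{and}\qquad s_e^+=\uu(e)+\delta-\ff(e).
\]
We maintain a flow $\ff$ that routes $\dd$ and has positive slacks. The small capacity violations that this permits are harmless.

\begin{lemma}[Rounding]\label{lem:round}
Suppose that $\ff$ routes $\dd$, has positive slacks, and has cost at most $F+1/2$, and that its entries are multiples of $2^{-b}$ for some $b=\Ot(1)$. Then an integral feasible flow of cost at most $F$ can be found in time $\Ot(m)$.
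\end{lemma}
\begin{proof}
The function $\Psi(\xx)=\cc^\top\xx+Z\sum_e\dist(\xx(e),[0,\uu(e)])$ is affine on the box $\prod_e[\lfloor\ff(e)\rfloor,\lceil\ff(e)\rceil]$, and $\Psi(\ff)\le F+1/2+Zm\delta<F+1$. If $b\ge1$, then every vertex meets an even number of edges on which $2^b\ff$ is odd, since $\dd$ is integral. Partition these edges into undirected cycles, and send $2^{-b}$ units around each in a direction that does not increase $\Psi$. This is possible because both directions stay in the box. Now $b$ has dropped by one, and we repeat.

We end with an integral $\xx$ in the box that routes $\dd$ and has $\Psi(\xx)\le F$. Its entries have absolute value at most $2U$. A violated capacity constraint would thus give $\Psi(\xx)\ge Z-2mU^2>F$. So $\xx$ is feasible and $\cc^\top\xx\le F$.
\end{proof}

\paragraph{The Potential.}
For a scale $\mu>0$, initially $2U^2$, we define
\[
\Phi=\frac{\cc^\top\ff-F}{\mu}+\sum_e\Bigl((s_e^-)^{-\theta}+(s_e^+)^{-\theta}\Bigr).
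\]
With $\psi(s)=\theta s^{-1-\theta}$, the gradient of $\Phi$ and our choice of lengths are
\[
g(e)=\cc(e)/\mu+\psi(s_e^+)-\psi(s_e^-)\qquad\text{and}\qquad\ell(e)=\psi(s_e^+)+\psi(s_e^-).
\]

\begin{lemma}[Optimality Gap]\label{lem:gap}
If $|g^\top\DD|\le\sum_e\ell(e)|\DD(e)|$ for all circulations $\DD$, then every feasible flow $\ff^*$ has cost at least $\cc^\top\ff-m\mu$.
\end{lemma}
\begin{proof}
Let $\DD=\ff-\ff^*$. Let $s$ range over the at most $2m$ slacks of $\ff$, and let $s^*\ge\delta$ be the corresponding slack of $\ff^*$. Then
\[
\frac{\cc^\top\DD}{\mu}=g^\top\DD+\sum_s\psi(s)(s-s^*)\le\sum_s\psi(s)\bigl(|s-s^*|+s-s^*\bigr).
\]
A term of the last sum vanishes unless $s>s^*$, and then it is at most $2\theta s^{-\theta}\le2\theta\delta^{-\theta}=4\theta$. So the sum is at most $8\theta m\le m$.
\end{proof}

\paragraph{Buffers.}
Let $q=1/(4\chi)$ and $\zeta=q\theta/(256\chi)$. We run Theorem \ref{thm:cycles} on $G$ with \emph{recorded} lengths $\tl$ and gradients $\tg$, and keep the candidates in a heap ordered by recorded ratio. Whenever we insert an edge $e$ into this data structure, we choose its recorded values so that, at that moment,
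\begin{equation}\label{eq:record}
|\tl(e)-\ell(e)|\le\tfrac q4\tl(e)\qquad\text{and}\qquad|\tg(e)-g(e)|\le\tfrac q4\tl(e).
\end{equation}
Every $a\in G\cup\Sigma$ has a \emph{buffer} $z(a)$, initially $0$, and its \emph{mass} is $\tl(a)|z(a)|$. The current flow is represented as
\[
\ff=\tf+\sum_{a\in G\cup\Sigma}z(a)\one_a,
\]
where $\tf$ is an explicit vector and $\one_a$ is the unit flow along the expansion of $a$.

To \emph{flush} a shortcut, we add its buffer to the buffers of both halves, with the signs given by their directions, and set it to zero. To flush an edge $e\in G$, we add $z(e)$ to $\tf(e)$ and set it to zero. Flushing does not change $\ff$. Whenever an update removes shortcuts from $\Sigma$, we flush them in order of decreasing height.

To \emph{refresh} an edge $e\in G$, we flush it, delete it from the data structure, and flush it once more. No remaining shortcut contains $e$, so now $\tf(e)=\ff(e)$. We then insert $e$ again with new values satisfying \eqref{eq:record}. Edges of $G$ are flushed only when they are refreshed.

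\paragraph{The Algorithm.}
At the start, and after each insertion, we add the new edges to the data structure and repeat the following loop.
\begin{enumerate}
\item If $\cc^\top\ff\le F+1/2$, recover $\ff$ by flushing all shortcuts in order of decreasing height, and round it by Lemma \ref{lem:round}. Output the result, answer \textsc{yes} from now on, and stop.
\item While some $a\in G\cup\Sigma$ has mass more than $\zeta$, flush it if it is a shortcut and refresh it otherwise.
\item If some candidate $C$ has recorded ratio more than $q$, orient it so that $\tg(C)<0$. Let $\eta$ be the power of two with $\zeta/2<\eta\,\tl(C)\le\zeta$. Send $\eta$ units around $C$ by adding to the buffers of its edges, and go to line 1. We call this a \emph{step}.
\item If $\cc^\top\ff-F>m\mu$, answer \textsc{no} and wait for the next insertion. Otherwise halve $\mu$, refresh all edges, and go to line 1.
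\end{enumerate}
Each shortcut stores the cost of its expansion, so a step can update $\cc^\top\ff$ in time $\Ot(\chi)$.

\begin{claim}[Stability]\label{clm:stable}
All slacks stay positive. In lines 3 and 4, including at every intermediate flow of a step, every edge satisfies $|\tl(e)-\ell(e)|\le\frac q2\tl(e)$ and $|\tg(e)-g(e)|\le\frac q2\tl(e)$.
\end{claim}
\begin{proof}
After line 2 all masses are at most $\zeta$. If $e$ occurs in the expansion of $a$, then $\tl(e)\le\tl(a)$. So item 3 of Theorem \ref{thm:cycles} gives $\tl(e)|\ff(e)-\tf(e)|\le\chi\zeta$. A step adds at most $\eta\,\tl(C)\le\zeta$ to the left-hand side.

The values of $e$ were recorded at flow $\tf(e)$ and at the current $\mu$. Let $s$ be one of its slacks at that time, which is positive by induction. Since $s\le U+2\delta\le1/\delta$, we have $\psi(s)\ge\theta/(2s)$, and so $\tl(e)\ge\theta/(4s)$ by \eqref{eq:record}. Therefore
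\[
|\ff(e)-\tf(e)|\le2\chi\zeta\cdot4s/\theta=qs/32.
\]
So this slack has changed by a factor within $1\pm q/32$, and it stays positive. Its value under $\psi$ has changed by a factor within $1\pm q/8$. Hence $\ell(e)$ and $g(e)$ have changed by at most $\frac q8\cdot2\tl(e)$, and the claim follows from \eqref{eq:record}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Correctness.} Steps add circulations, so $\ff$ always routes $\dd$. The answer \textsc{yes} is correct by Lemma \ref{lem:round}, and it remains correct after further insertions. In line 4, Theorem \ref{thm:cycles} shows that all cycles of $G$ have recorded ratio at most $\chi q=1/4$. By Fact \ref{fact:decomp} and Claim \ref{clm:stable}, every circulation $\DD$ satisfies
\[
|g^\top\DD|\le\Bigl(\frac14+\frac q2\Bigr)\sum_e\tl(e)|\DD(e)|\le\sum_e\ell(e)|\DD(e)|.
\]
So the answer \textsc{no} is correct by Lemma \ref{lem:gap}.

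\emph{Number of steps.} Initially $\Phi\le5m$, and an insertion adds at most $4$. The scale is halved only when $1/2<\cc^\top\ff-F\le m\mu$. This happens $O(\log m)$ times and adds at most $m$ to $\Phi$ each time. During a step, Claim \ref{clm:stable} bounds the derivative of $\Phi$ along $C$ by $\tg(C)+\frac q2\tl(C)\le-\frac q2\tl(C)$. So a step lowers $\Phi$ by at least $q\zeta/4$. Hence $\Phi\le O(m\log m)$ throughout. As $\Phi>0$ before every step, the number of steps is
\[
N=O\bigl(m\log m/(q\zeta)\bigr)=\Ot(m\chi^3).
\]

\emph{Size of the numbers.} A newly inserted edge has slacks at least $\delta$. In lines 2 to 4 we have $\cc^\top\ff>F$, so every slack satisfies $s^{-\theta}\le\Phi\le m^2$, and thus $m^{-2/\theta}\le s\le1/\delta$. All recorded lengths therefore lie between $2^{-O(\log m)}$ and $2^{O(\log^2m)}$. Multiplying lengths and gradients by a fixed power of two inside the data structure preserves ratios and makes all lengths at least $1$, as required. Values satisfying \eqref{eq:record} need $\Ot(1)$ bits and can be computed in time $\Ot(1)$. Every $\eta$ is a power of two with exponent of absolute value $\Ot(1)$. So flows are represented exactly, in the form needed for Lemma \ref{lem:round}.

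\emph{Work on buffers.} The length of a shortcut is the sum of the lengths of its halves, so flushing never increases the total mass. A step increases it by at most $\zeta$, and a refresh in line 2 decreases it by more than $\zeta$. Thus line 2 makes at most $N$ refreshes overall. Next consider the sum of the masses weighted by height. A step increases it by at most $\zeta\log^2m$, no flush increases it, and flushing a shortcut of mass more than $\zeta$ decreases it by more than $\zeta$. So there are at most $N\log^2m$ such flushes. Every other flush of a shortcut happens at its removal or at the very end, and is charged to its creation.

\emph{Total time.} The data structure receives $O(N+m\log m)=\Ot(m\chi^3)$ updates. We initialize it with a value $M=\Ot(m\chi^3)\le m^2$ larger than this bound. The counts above hold for every prefix of the execution with at most $M$ updates, so the budget is never exhausted. The data structure takes time $M\chi$, and each step takes time $\Ot(\chi)$. The total is $\Ot(m\chi^4)=m\cdot e^{O(\log^{3/4}m)}$.
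\end{proof}

\end{document}
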